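# Large deviations for critical points and nodal domains of Gaussian fields, and sharp rarefaction of real hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu and Nicolaescu proved a law of large numbers for the critical points of smoothed white noise on a torus. For a class of smoothings that includes the heat kernel and smooth band-limited cutoffs, we prove the full large deviation principle at volume speed, in every dimension. We prove the same for the nodal domains of the corresponding Euclidean fields, including the Bargmann–Fock field. In a fixed region of $\mathbb R^m$, both counts have tail $\exp(-\Theta(n^{1+1/m}\log n))$. Finally, for small $\varepsilon$, a Kostlan hypersurface of degree $d$ in $\mathbb{RP}^m$ has total Betti number at least $\varepsilon d^m$ with probability $\exp(-\Theta(d^{m+1}))$. The previous upper bound was $e^{-cd}$.

## 1. Results

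Let $a$ be a real even Schwartz function on $\mathbb R^m$, and let $k(x)=(2\pi)^{-m}\int a(\xi)e^{i\xi\cdot x}d\xi$. Put $f=k*W$, where $W$ is white noise on $\mathbb R^m$ (the *Euclidean case*) or on $\mathbb R^m/R\mathbb Z^m$ (the *periodic case*). For $a(\xi)=\mathfrak a(|\xi|)$, the periodic field is the rescaled random Fourier series $\Phi^R_{\mathfrak a}$ of [FN].

We fix $p\in(1,\infty]$, with conjugate exponent $q\in[1,\infty)$, and assume:

- if $p<\infty$, then $ce^{-C|\xi|^p}\le |a(\xi)|\le Ce^{-c|\xi|^p}$;
- if $p=\infty$, then $a$ has compact support and $a(0)\ne0$.

Heat-kernel smoothing and the Bargmann–Fock field have $p=2$.

Let $U=(0,R)^m$, and let $\mathcal Z_R$ be one of the following sets.

**(C)** In either case, the critical points in $U$ whose Morse index lies in a fixed nonempty set $\mathcal I$.

**(N)** In the Euclidean case, for a fixed level $u$, one measurably chosen point from each component of $\{f\ge u\}$ contained in $U$. One may also include the components of $\{f\le u\}$. For $u=0$ this counts nodal domains.

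Write $N_R=|\mathcal Z_R|$ and $\mu_R=R^{-m}\sum_{y\in\mathcal Z_R}\delta_{y/R}$.

**Theorem 1 (large deviations).** The limit $\Lambda(\lambda)=\lim_{R\to\infty} R^{-m}\log\mathbb Ee^{\lambda N_R}$ exists and is finite for every real $\lambda$. Let $I$ be its Legendre transform.

1. On finite measures on $[0,1]^m$ with the weak topology, $\mu_R$ satisfies the large deviation principle with speed $R^m$ and good rate function
$$\mathcal J(\mu)=\int I\Big(\frac{d\mu}{dx}\Big)dx\ \text{ if }\mu\ll dx,\qquad \mathcal J(\mu)=\infty\ \text{ otherwise.}$$
2. $I$ vanishes exactly at $\gamma=\lim R^{-m}\mathbb EN_R$. Hence, for every neighbourhood $\mathcal O$ of $\gamma\,dx$, we have $\mathbb P(\mu_R\notin\mathcal O)\le e^{-c_{\mathcal O}R^m}$ for large $R$.
3. For large $t$, $I(t)=\infty$ if $p=\infty$, and $I(t)\ge ct^{1+p/m}$ if $p<\infty$. In case (C) with $m\in\mathcal I$ and $p<\infty$, also $I(t)\le Ct^{1+p/m}$.

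**Theorem 2 (sharp tails).** In the Euclidean case, let $O$ be a nonempty bounded open set. Let $N$ be the number of critical points, of local maxima, or of nodal domains contained in $O$. For large $n$,
$$\exp(-C_On^{1+1/m}\log n)\le\mathbb P(N\ge n)\le\exp(-c_On^{1+1/m}\log n).$$

Let $P=\sum_{|\alpha|=d}\binom d\alpha^{1/2}\zeta_\alpha X^\alpha$ be the Kostlan form in $m+1$ variables, with independent standard Gaussians $\zeta_\alpha$. Let $b_*(P)$ be the total $\mathbb Z/2$ Betti number of its zero set in $\mathbb{RP}^m$.

**Theorem 3 (sharp rarefaction).** There are $c,C>0$, depending only on $m$, such that for $d\ge2$ and $n\ge C(d\log d)^{m/2}$,
$$\mathbb P(b_*(P)\ge n)\le\exp(-c\,n^{1+2/m}/d).$$
The same bound holds for the number of critical points of $P|_{S^m}$. For $0<\varepsilon<2^{-m}$ and large $d$,
$$e^{-Cd^{m+1}}\le\mathbb P(b_*(P)\ge\varepsilon d^m)\le e^{-c\varepsilon^{1+2/m}d^{m+1}}.$$

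### Previous results

*Critical points.* Fu and Nicolaescu [FN] obtained variance asymptotics and a strong law. Gass–Stecconi [GS] and Ancona–Letendre [AL] proved that all moments are finite. Ancona, Gass, Letendre and Stecconi [AGLS] found the asymptotics of all cumulants, which give deviation probabilities $O(R^{-s})$ for every $s$. Hegde [H] showed that the hole probability is $\exp(-R^{m+o(1)})$. For $m=1$, exponential concentration of zeros is due to Basu, Dembo, Feldheim and Zeitouni [BDFZ], and overcrowding estimates are in [P1, FFP].

*Nodal domains.* The law of large numbers is due to Nazarov and Sodin [NS2]. Exponential concentration was known for Laplace eigenfunctions [NS1, P2]. For fields such as Bargmann–Fock, the known bounds were stretched exponential for the lower tail [RV, BMR], and superpolynomial for both tails under further conditions when $m\ge3$ [M].

*Rarefaction.* Gayet and Welschinger [GW] proved the bound $e^{-cd}$ for nearly maximal curves. Diatta and Lerario [DL] proved $\mathbb P(b_*\ge\varepsilon d^m)\le Ce^{-cd}$. Ancona [A] treated general ambient varieties.

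To my knowledge, the large deviation principle is new even for $m=1$, and for $m\ge2$ no exponential moment of the Euclidean critical point count was known. Our results do not cover monochromatic waves. Some assumption on $a$ beyond the Schwartz condition of [FN] is necessary; see the end of §5.

### Method

In several variables there is no Jensen formula bounding the number of zeros of a map by its growth. We argue as follows instead.

1. Many critical points force many small Hessian determinants.
2. A weighted Kac–Rice inequality charges a small factor for each of these, provided the gradients at the points are not too dependent.
3. An $L^2$ extension theorem shows that a fixed fraction of the points always meets this proviso.

The third step adapts Demailly's use of the Ohsawa–Takegoshi theorem [D]. It is an analytic relative of the comparison of symbolic and ordinary powers in [ELS]. The lower bounds use barriers, as in [NS1].

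## 2. Four lemmas

Call a family of functions $(b_y)_{y\in Y}$ *diagonal* if $b_y(y)\ne0$ and $b_y$ vanishes on $Y\setminus\{y\}$. For a zero $y$ of an entire map $F:\mathbb C^m\to\mathbb C^m$, the classical *Bezoutian* is
$$B_y(w)=\det\int_0^1F'(y+t(w-y))\,dt .$$
The matrix sends $w-y$ to $F(w)$. So $B_y$ vanishes at every other zero of $F$, while $B_y(y)=\det F'(y)$.

**Lemma 1.** Let $Y\subset B(x,r)\subset\mathbb C^m$, $T\ge2$ and $s\ge0$. Suppose a diagonal family is holomorphic and bounded by $1$ on $B(x,Tr)$, with $|b_y(y)|\ge e^{-s}$. Then $|Y|\le C_m(1+s/\log T)^m$.

*Proof.* Take $n=\lceil C_m'+2s/\log T\rceil$, with $C_m'$ so large that $2(n^m+1)T^{-n}<e^{-s}$. On $B(x,r)$, each $b_y$ is within $2T^{-n}$ of its Taylor polynomial of degree less than $n$. If $Y$ contained $n^m+1$ points, the values of their Taylor polynomials at these points would form a strictly diagonally dominant matrix. That matrix would be invertible, yet its rank is at most $n^m$. ∎

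We use the following case of the main theorem of Ohsawa [O]. If $\psi$ is plurisubharmonic on $\mathbb C^m$ and $\psi(z)>-\infty$, there is an entire function $g$ with $g(z)=1$ and
$$\int_{\mathbb C^m}|g|^2e^{-\psi}(1+|w-z|^2)^{-m-1}\le C_me^{-\psi(z)}.\tag{1}$$

**Lemma 2.** Let $(b_y)_{y\in Y}$ be a finite diagonal family of entire functions, and put $\Sigma=\sum|b_y|$. Let $A\in\mathbb N$ and $S\subset Y$ satisfy $A^m|S|<|Y|$. Then there are $z\in Y\setminus S$ and an entire function $g$ with $g(z)=1$, $g|_S=0$, and
$$|g(w)|\le C_mr^{-m}(1+|w-z|)^{m+1}\Big(\frac{\sup_{B(w,r)}\Sigma}{|b_z(z)|}\Big)^{m/A}\qquad(0<r\le1).$$
If all the $b_y$ are $R\mathbb Z^m$-periodic, then $g$ vanishes on $S+R\mathbb Z^m$.

*Proof.* Vanishing to order $A$ at a point imposes at most $A^m$ linear conditions. So some combination $\Pi=\sum c_yb_y$ with $\max|c_y|=1$ vanishes to order $A$ on $S$. Choose $z$ with $|c_z|=1$. Then $|\Pi|\le\Sigma$ and $|\Pi(z)|=|b_z(z)|\ne0$, so $z\notin S$.

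Apply (1) with $\psi=\frac{2m}A\log|\Pi|$. If $\Pi$ vanishes to order $A$ at $x$, then $e^{-\psi}\ge c|w-x|^{-2m}$ near $x$. This is not integrable, so $g(x)=0$. The stated bound follows from (1) and the submean inequality for $|g|^2$ on $B(w,r)$. ∎

Now let $\Omega$ be a finite disjoint union of bounded open subsets of $\mathbb R^l$, and let $X:\Omega\to\mathbb R^l$ be a smooth centred Gaussian field. Put $J=|\det X'|$. For finite $S\subset\Omega$, put $D(S)=\det\operatorname{Cov}(X|_S)^{1/2}$, with $D(\emptyset)=1$. Define
$$\Xi=\sum_S\frac{D(S)}{\prod_{y\in S}J(y)}\ \ge 1,$$
where $S$ runs over all finite sets of nondegenerate zeros of $X$.

**Lemma 3.** $\mathbb E\,\Xi\le e^{|\Omega|}$.

*Proof.* Let $\Omega_n\subset\Omega^n$ be the open set on which $\mathbf X=(X(x_1),\dots,X(x_n))$ is nondegenerate. Let $v_\epsilon$ be the volume of an $\epsilon$-ball in $\mathbb R^{ln}$. By the inverse function theorem,
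$$n!\sum_{|S|=n}\frac{D(S)}{\prod_SJ}\le\liminf_{\epsilon\to0}\frac1{v_\epsilon}\int_{\Omega_n}D\,\mathbf 1_{|\mathbf X|<\epsilon}.$$
The density of $\mathbf X$ is at most $1/D$. By Fatou's lemma, the right side has expectation at most $|\Omega|^n$. Divide by $n!$ and sum. ∎

Say that $z$ is *$\theta$-free over $S$* if, for every unit vector $v\in\mathbb R^l$, some Cameron–Martin element of $X$ of norm at most $\theta$ vanishes on $S$ and equals $v$ at $z$.

**Lemma 4.** Let $Y$ be a finite set of nondegenerate zeros, and let $\tau>0$. Suppose that for every $S\subset Y$ with $A^m|S|<|Y|$, some $z\in Y\setminus S$ is $\theta$-free over $S$ for a $\theta$ with $\theta^lJ(z)\le e^{-\tau}$. Then $|Y|\le A^m\tau^{-1}\log\Xi$.

*Proof.* Let $z$ be $\theta$-free over $S$. Subtract from $v\cdot X(z)$ any linear function of $X|_S$. The resulting functional equals $1$ on a Cameron–Martin element of norm at most $\theta$, so its variance is at least $\theta^{-2}$. The conditional covariance of $X(z)$ given $X|_S$ is therefore at least $\theta^{-2}\mathrm{Id}$. Hence $D(S\cup\{z\})\ge\theta^{-l}D(S)$.

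Start from $S=\emptyset$ and add the points given by the hypothesis until $A^m|S|\ge|Y|$. Each step multiplies $D(S)/\prod_SJ$ by at least $e^\tau$. Thus $\Xi\ge e^{\tau|Y|/A^m}$. ∎

## 3. Nearly degenerate critical points are rare

In §§3–5, $R\ge R_0$ is large. Constants depend only on $m$ and $a$ unless indicated.

### An exponential norm

Put $\|V\|_R=\inf\{s>0:\mathbb Ee^{|V|/s}\le e^{R^m}\}$. By Hölder's inequality this is a norm. It is monotone in $|V|$, and
$$\|R^m\|_R=1,\qquad \mathbb E|V|\le R^m\|V\|_R,\qquad\mathbb P(|V|\ge t)\le e^{R^m-t/\|V\|_R}.\tag2$$
Let $Q(W)=\sum\lambda_i\zeta_i^2$ be a nonnegative quadratic form in the noise. Since $\mathbb Ee^{sQ}=\prod(1-2s\lambda_i)^{-1/2}$,
$$\|Q\|_R\le4\max\big(\max_i\lambda_i,\ R^{-m}\mathbb EQ\big).\tag3$$

### Growth of the field

By Young's inequality, $|a(\xi)|e^{|\xi||y|}\le Ce^{-|\xi|+C|y|^q}$. So $f$ is almost surely entire, and $\mathbb E|f(w)|^2\le Ce^{C|\operatorname{Im}w|^q}$. For a large constant $\kappa$ and $x\in\mathbb R^m$, define
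$$M(x)^2=1+\int_{\mathbb C^m}|f(w)|^2e^{-\kappa|\operatorname{Im}w|^q}(1+|\operatorname{Re}w-x|)^{-2m}.$$
Then $M(x')\le(1+|x-x'|)^mM(x)$. Cauchy's estimates give
$$|\partial^\alpha f(w)|\le CM(x)(1+|w-x|)^me^{C|\operatorname{Im}w|^q}\qquad(|\alpha|\le3).\tag4$$
Let $U^+=(-1,R+1)^m$. The quadratic form $\int_{U^+}(M^2-1)$ has mean at most $CR^m$. By Plancherel's theorem on each plane $\operatorname{Im}w=y$, its operator norm is at most $C$. So (3) gives
$$\Big\|\int_{U^+}M^2\Big\|_R\le C.\tag5$$

Write $h^\flat=\sum_{n\in\mathbb Z^m}h(\cdot+Rn)$ in the periodic case, and $h^\flat=h$ in the Euclidean case. Let $\mathcal H$ be the Cameron–Martin space of $f$.

**Lemma 5.** There is $\delta>0$ with the following property. Suppose $h$ is entire, real on $\mathbb R^m$, and $|h(w)|\le(1+|w-z|)^{-m-1}e^{\delta|\operatorname{Im}w|^q}$ for some real $z$. Then $\|h^\flat\|_{\mathcal H}\le C$.

*Proof.* The squared norm is $(2\pi)^{-m}\int|\hat h/a|^2$ in the Euclidean case, and $R^{-m}\sum_{\xi\in(2\pi/R)\mathbb Z^m}|\hat h/a|^2$ in the periodic case. Shifting the contour gives $|\hat h(\xi)|\le Ce^{\delta s^q-s|\xi|}$ for every $s\ge0$.

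If $q=1$, then $\hat h$ is bounded and supported in $|\xi|\le\delta$, where $|a|\ge c$ for small $\delta$. If $q>1$, take $s=K|\xi|^{p-1}$, with $K$ large and then $\delta$ small. This gives $|\hat h/a|\le Ce^{-|\xi|^p}$. ∎

### The key estimate

For nodal domains we also need critical points on the faces of a grid. Let $\emptyset\neq E\subset\{1,\dots,m\}$ and $L\ge1$, and put
$$\Gamma=\{x\in\mathbb R^m:x_i\in L\mathbb Z\text{ for }i\notin E\}.$$
The main case is $\Gamma=\mathbb R^m$, and it is the only one allowed when $f$ is periodic.

The critical points of $f|_\Gamma$ form the real zero set $Z$ of the entire map $F$ given by
$$F_i=\partial_if\quad(i\in E),\qquad F_i=\tfrac L\pi\sin(\pi w_i/L)\quad(i\notin E).$$
By Bulinskaya's lemma [AT, Ch. 11], they are almost surely nondegenerate. At such a point, $J=|\det F'|$ is the absolute Hessian determinant of $f|_\Gamma$.

Call $y\in Z$ *$\tau$-good* if $M(y)\le e^\tau$ and $J(y)\ge e^{-(m+3)\tau}$. Let $N^{\rm bad}_\tau$ be the number of points of $Z\cap U$ that are not $\tau$-good.

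**Proposition 6.** For $\tau\ge\tau_0$, uniformly in $R$ and $L$:

(a) A ball of radius $r\in[1,\tau^{1/q}/2]$ contains at most $C\big(\tau/\log(\tau^{1/q}/r)\big)^m$ good points.

(b) $\|N_\tau^{\rm bad}\|_R\le C/\tau$.

*Proof.* By (4), the Bezoutians of $F$ satisfy
$$|B_y(w)|\le CM(y)^m(1+|w-y|)^{m^2}e^{C|\operatorname{Im}w|^q}.\tag6$$
For good $y\in B(x,r)$, this is at most $e^{C\tau}$ on the complex ball $B(x,\tau^{1/q})$. So Lemma 1 gives (a).

For (b), let $Y=\{y\in Z\cap U:J(y)M(y)^m\le e^{-3\tau}\}$.

*Step 1: bad points outside $Y$.* Such a point has $M(y)>e^\tau$ and $J(y)\ge M(y)^{-m-3}$. If $B(x,1)$ contains one, then $M(x)\ge ce^\tau$. By (6) and Lemma 1 with $T=2$, their number in $B(x,1)$ is at most
$$C(1+\log M(x))^m\le CM(x)\le Ce^{-\tau}M(x)^2 .$$
Integrate over $x\in U^+$ and use (5). The total number of these points has norm at most $Ce^{-\tau}$.

*Step 2: a summable diagonal family.* Put $j(y)=J(y)/M(y)^m\le C$. By (6), $B_y/M(y)^m$ is $C$-Lipschitz on $B(y,1)$. So every other point of $Z$ is at distance at least $cj(y)$ from $y$. The balls $B(y,cj(y)/2)$ are therefore disjoint, and the sum of $j(y)^m$ over the points of $Z$ in any unit cube is at most $C$.

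Let $K=m^2+3m+4$ and $\chi(w)=\prod_i\big(\sin(\sigma w_i)/(\sigma w_i)\big)^K$. Here $\sigma\in(\pi/R)\mathbb Z\cap[\sigma_0,2\sigma_0]$, and the constant $\sigma_0$ is so small that
$$|\chi(w)|\le C(1+|w|)^{-K}e^{\frac\delta2|\operatorname{Im}w|^q}.$$
We have $\chi(0)=1$, and $\chi$ vanishes to second order on $R\mathbb Z^m\setminus\{0\}$. For $y\in Y$, set
$$b_y=\big(j(y)^mM(y)^{-m}B_y\,\chi(\cdot-y)\big)^\flat .$$
This family is diagonal, and $|b_y(y)|=j(y)^{m+1}$. By (6) and the bound on unit cubes,
$$\sum_{y\in Y}|b_y(w)|\le Ce^{C|\operatorname{Im}w|^q}\sum_{y\in Z}j(y)^m(1+|w-y|)^{m^2-K}\le Ce^{C|\operatorname{Im}w|^q}.$$

*Step 3: free points.* Let $S\subset Y$ with $A^m|S|<|Y|$. If the constant $A$ is large enough, Lemma 2 with $r=1$ gives $z\in Y\setminus S$ and $g$ with
$$|g(w)|\le Cj(z)^{-1/(4m)}(1+|w-z|)^{m+1}e^{\frac\delta4|\operatorname{Im}w|^q}.$$
For a unit vector $v\in\mathbb R^E$, put
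$$h(w)=g(w)\overline{g(\bar w)}\,\chi(w-z)\;v\cdot(w-z).$$
Then $\nabla h(z)=v$ and $\nabla h=0$ on $S$. In the periodic case, $\nabla h$ also vanishes at all nonzero $R\mathbb Z^m$-translates of these points. So $\nabla h^\flat(z)=v$ and $\nabla h^\flat|_S=0$.

By Lemma 5, $\|h^\flat\|_{\mathcal H}\le\theta:=Cj(z)^{-1/(2m)}$, and we may assume $\theta\ge1$. Thus $z$ is $\theta$-free over $S$ for the field $X=(\partial_if)_{i\in E}$ on $\Omega=\Gamma\cap U$. Moreover,
$$\theta^{|E|}J(z)\le\theta^mJ(z)=C\big(J(z)M(z)^m\big)^{1/2}\le e^{-\tau}.$$
Lemma 4 gives $|Y|\le A^m\tau^{-1}\log\Xi$. Since $|\Omega|\le R^m$, Lemma 3 gives $\|\log\Xi\|_R\le1$. Together with Step 1, this proves (b). ∎

## 4. Proof of Theorem 2

**Upper bound.** Every bounded nodal domain contains an extremum, so it suffices to count critical points. By stationarity, assume $O\subset U$ for some fixed $R$. Proposition 6(a) with $r=1$ gives
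$$N\le C_O(\tau/\log\tau)^m+N_\tau^{\rm bad}.$$
Take $\tau=c_On^{1/m}\log n$, with $c_O$ so small that the first term is at most $n/2$. By (2) and Proposition 6(b), $\mathbb P(N\ge n)\le e^{R^m-c\tau n}$, as required.

For the lower bound we need a small-ball estimate. It holds in both the Euclidean and periodic cases.

**Lemma 7.** Let $T\ge4$ and $\tau\ge\max(\log T,(rT)^q)$. Let $\mathcal K$ be a union of $\nu$ cubes of side $2r$, and let $h\in\mathcal H$. Then
$$\mathbb P\big(\sup_{\mathcal K}|f-h|<e^{-\tau}\big)\ge\exp\big(-\tfrac12\|h\|_{\mathcal H}^2-C\nu\tau(\tau/\log T)^m\big).$$

*Proof.* The Cameron–Martin inequality for symmetric sets reduces the claim to $h=0$. At the centre $x$ of each cube, expand $f(x+rw)=\sum c_\alpha w^\alpha$. By Cauchy's formula, $c_\alpha$ has standard deviation at most $e^{C\tau}T^{-|\alpha|}$.

It suffices to have $|c_\alpha|\le e^{-\tau}2^{-|\alpha|-m-1}$ for all $\alpha$ and all cubes. Each condition has probability at least $\mathbb P(|\zeta|\le e^{-C_1\tau}T^{|\alpha|/2})$, where $\zeta$ is standard Gaussian. For $|\alpha|\le4C_1\tau/\log T$, this is at least $e^{-C\tau}$. For larger $|\alpha|$ it is at least $\mathbb P(|\zeta|\le T^{|\alpha|/4})$, and the product of these numbers is at least $c$.

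Šidák's inequality [S] says that symmetric constraints on centred jointly Gaussian variables hold together with at least the product of their probabilities. This gives the bound. ∎

Let $T_d$ be the Chebyshev polynomial, and put $\Psi_d(x)=\sum_iT_d(x_i)-m+1$. The absolute values of its coefficients sum to at most $2m3^d$. The consecutive minima of $T_d$ give the following property.

(∗) The cube $[-1,1]^m$ contains $(\lceil d/2\rceil-1)^m$ boxes with disjoint interiors. On the boundary of each box $\Psi_d\le-1$, and at some point inside it $\Psi_d=1$.

**Lower bound.** Assume $[-r,r]^m\subset O$ with $r\le1$. Put $K=d+m+1$, $\sigma=\delta/(K\sqrt m)$, and
$$h(w)=2e^{-\tau}\Psi_d(w/r)\prod_i\big(\sin(\sigma w_i)/(\sigma w_i)\big)^K.$$
Lemma 5 gives $\|h\|_{\mathcal H}\le e^{-\tau+C_rd\log d}$. Choose $\tau=C_rd\log d$, so that $\|h\|_{\mathcal H}\le1$.

For large $d$, the product in $h$ is at least $1/2$ on $[-r,r]^m$. If $|f-h|<e^{-\tau}$ there, each rescaled box of (∗) contains a nodal domain and a local maximum of $f$. By Lemma 7 with $T=\tau^{1/q}$, this has probability at least $\exp(-C_Od^{m+1}\log d)$. Take $d=\lceil 2n^{1/m}\rceil+2$. ∎

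## 5. Proof of Theorem 1

Let $\operatorname{dist}$ be the bounded Lipschitz metric on finite measures on $[0,1]^m$. For two families of random measures, define the pseudometric
$$\Delta(\mu,\nu)=\limsup_{R\to\infty}\|R^m\operatorname{dist}(\mu_R,\nu_R)\|_R .$$

A *local sum* is a family
$$\nu_R=R^{-m}\sum_{x\in L\mathbb Z^m\cap U}G(f(x+\cdot))\,\delta_{x/R},$$
where $L\in\mathbb N$ and $G\ge0$ is bounded and uniformly continuous on $C^3([-L,L]^m)$.

An *independent sum* is a family $R^{-m}\sum_x X_x\delta_{x/R}$, where $x\in b\mathbb Z^m$ runs over the points with $x+[0,b]^m\subset\bar U$. The $X_x\ge0$ are bounded and i.i.d. Neither $b$ nor their law depends on $R$.

We show that $\mu$ is a $\Delta$-limit of local sums, and hence of independent sums. We then transfer Cramér's theorem, following the method of exponential approximation [DZ, §4.2].

### 5.1. Local approximation in case (C)

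Choose a continuous $\rho\ge0$ with compact support in $(-1,1)^m$ whose integer translates sum to $1$. Put
$$G(\varphi)=\omega_1(\|\varphi\|_{C^3})\sum_{\nabla\varphi(y)=0}\rho(y)\,\omega_2(\nabla^2\varphi(y)).$$
The cutoffs are continuous, with values in $[0,1]$:

- $\omega_1$ has compact support and equals $1$ on $[0,Ce^\tau]$, where $C$ is large in terms of (4).
- $\omega_2$ vanishes unless the index is in $\mathcal I$ and $|\det|>\frac12e^{-(m+3)\tau}$. It equals $1$ if the index is in $\mathcal I$ and $|\det|\ge e^{-(m+3)\tau}$.

By the implicit function theorem, the sum in $G$ is continuous in the $C^2$ topology. Bounded subsets of $C^3$ are relatively compact in $C^2$. So $G$ is bounded and uniformly continuous, and it defines a local sum $\nu$ with $L=1$.

Each counted critical point sends total mass at most $1$ to neighbouring lattice points, and exactly $1$ if it is good. Near $\partial U$, the good points and the lattice terms contribute $O_\tau(R^{m-1})$. Moving the mass of the remaining good points also costs $O_\tau(R^{m-1})$. Hence
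$$R^m\operatorname{dist}(\mu_R,\nu_R)\le2N_\tau^{\rm bad}+C_\tau R^{m-1}.$$
Proposition 6 gives $\Delta(\mu,\nu)\le C/\tau$.

### 5.2. Local approximation in case (N)

We treat $\{f\ge u\}$. To include $\{f\le u\}$, add the construction for $(-f,-u)$ with the same parameters.

Consider the grid of closed cubes of side $L$. Let $V_L$ count the critical points in $U$ of the restrictions of $f$ to faces of dimension less than $m$, including the vertices. These faces are covered by $CR^m/L$ unit balls. So Proposition 6, applied to each nonempty proper subset $E$, gives
$$\|V_L\|_R\le C/\tau+C_\tau/L.\tag7$$

Let $V'_\eta$ count the critical points in $U$ with $|f-u|\le\eta$. We claim that
$$\|V'_\eta\|_R\le C/\tau\quad\text{for }\eta\le\eta(\tau).\tag8$$

Call a unit cube *marked* if it contains a good point $y$ of this kind. By (4), $|(f-u,\nabla f)|\le C_\tau\eta$ on $B(y,\eta)$. The vector $(f,\nabla f)(0)$ is nondegenerate, and the covariance of $f$ is Schwartz. So the joint covariance of these vectors at any sufficiently separated points is at least $c\,\mathrm{Id}$.

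Split the unit cubes into a bounded number of sufficiently separated classes. Given $n$ cubes in one class, apply Markov's inequality to the volume of the $n$-tuples of nearby points at which $|(f-u,\nabla f)|\le C_\tau\eta$. The probability that all $n$ cubes are marked is at most
$$(c\eta^m)^{-n}(C_\tau\eta)^{(m+1)n}\le(C'_\tau\eta)^n.$$
So the number $V$ of marked cubes in a class satisfies $\mathbb Ee^{\lambda V}\le(1+C'_\tau\eta e^\lambda)^{(R+1)^m}$ for $\lambda>0$. Thus $\|V\|_R\to0$ as $\eta\to0$, uniformly in $R$. Proposition 6 now gives (8).

For $\varphi\in C([0,L]^m)$, let $\beta(\varphi,s)$ be the number of components of $\{\varphi\ge u-s\}$ that meet $\{\varphi\ge u+s\}$. If $\|\varphi-\varphi'\|_\infty\le\epsilon$, the inclusions between these sets give $\beta(\varphi',s+\epsilon)\le\beta(\varphi,s)$. Let $H=H(\tau,L)$ bound the number of good critical points in a grid cube. Then
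$$G(\varphi)=\frac1\eta\int_0^\eta\min(H,\beta(\varphi,s))\,ds$$
is bounded and $(H/\eta)$-Lipschitz. Let $\nu$ be its local sum.

For a grid cube $Q=x+[0,L]^m\subset U$, let $n_Q$ count the components of $\{f\ge u\}$ in its interior. Let $V(Q)$ count the points of $Q$ that contribute to $V_L+V'_\eta$. Write $A_s=Q\cap\{f\ge s\}$.

Almost surely, $f$ is a stratified Morse function on $Q$ and $u$ is a regular value. For regular values $s<t$, Morse theory on manifolds with corners [AT, Ch. 9] bounds $\dim H_*(A_s,A_t)$ by the number of critical points on all faces with values in $[s,t]$.

Now $\beta(f|_Q,s)$ is the rank of $H_0(A_{u+s})\to H_0(A_u)\to H_0(A_{u-s})$. By the exact sequences of the two pairs, it differs from $b_0(A_u)$ by at most $2V(Q)$, for almost every $s\le\eta$. Each component of $A_u$ meeting $\partial Q$ contains a local maximum of $f|_{\partial Q}$, so $|b_0(A_u)-n_Q|\le V(Q)$. Finally, $n_Q\le H+N_\tau^{\rm bad}(Q)$, where the last term counts the bad critical points in $Q$. Therefore
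$$|n_Q-G(f(x+\cdot))|\le3V(Q)+N_\tau^{\rm bad}(Q).$$

At most $V_L$ of the components contained in $U$ meet the walls of the grid. Any other component that we have omitted contains a local maximum within distance $L$ of $\partial U$. Summing over the cubes gives
$$R^m\operatorname{dist}(\mu_R,\nu_R)\le C(N_\tau^{\rm bad}+V_L+V'_\eta)+C_{\tau,L}R^{m-1}.$$
Choose $\tau$ large, then $L$ large and $\eta$ small. By (7) and (8), $\Delta(\mu,\nu)$ is as small as we wish.

### 5.3. From local sums to independent sums

Fix a local sum. Choose $k_\ell\to k$ in the Schwartz topology, with $k_\ell$ supported in $[-\ell,\ell]^m$, and put $f_\ell=k_\ell*W$. For every $\epsilon>0$,
$$|G(\varphi)-G(\varphi')|\le\epsilon+C_\epsilon\|\varphi-\varphi'\|_{C^3}^2.$$
By Sobolev's inequality,
$$\sum_{x\in L\mathbb Z^m\cap U}\|f-f_\ell\|^2_{C^3(x+[-L,L]^m)}\le C_L\sum_{|\alpha|\le m+3}\int_{[-L,R+L]^m}|\partial^\alpha(f-f_\ell)|^2 .$$
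By Plancherel's theorem and (3), the $\|\cdot\|_R$-norm of the right side tends to $0$ as $\ell\to\infty$, uniformly in $R\ge L$. So replacing $f$ by $f_\ell$ makes an arbitrarily small $\Delta$-error.

Next, take blocks whose side $b$ is a large multiple of $L$. Discard the incomplete blocks, and the terms within distance $L+\ell$ of a block boundary. Move the remaining mass of each block to its corner. The $\Delta$-error is at most $C\|G\|_\infty(L+\ell)/b$.

The mass of each block now depends only on the noise in that block, so we have an independent sum. Its law is the same in the periodic and Euclidean cases.

### 5.4. Transfer of the large deviation principle

We now have independent sums $\nu^j$ with $\Delta(\mu,\nu^j)\to0$. For $\nu^j$, put $\Lambda_j(\lambda)=b^{-m}\log\mathbb Ee^{\lambda X_0}$, and let $I_j$ be its Legendre transform. For Lipschitz $\phi$, put $\Lambda^R(\phi)=R^{-m}\log\mathbb Ee^{R^m\mu_R(\phi)}$.

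Each $\nu^j$ has bounded mass, so $\limsup_R\Lambda^R(\lambda)<\infty$ for every constant $\lambda$. This gives exponential tightness. It also shows that the convex functions $t\mapsto\Lambda^R(t\phi)$ are uniformly Lipschitz on any compact interval, for large $R$.

*Existence of $\Lambda$.* Fix $s\in(0,1)$. For large $j$, Hölder's inequality gives
$$\limsup_R\Lambda^R(\phi)\le(1-s)\int\Lambda_j\Big(\frac\phi{1-s}\Big)+s,$$
$$\int\Lambda_j(\phi)\le(1-s)\liminf_R\Lambda^R\Big(\frac\phi{1-s}\Big)+s.$$
Apply these to multiples of $\phi$, let $j\to\infty$, and then let $s\to0$. We find that $\lim_R\Lambda^R(\phi)$ and $\lim_j\int\Lambda_j(\phi)$ exist and are equal. Constant $\phi$ shows that $\Lambda$ exists and $\Lambda_j\to\Lambda$. By convexity the convergence is locally uniform. Hence $\Lambda^R(\phi)\to\int\Lambda(\phi)$.

*Upper bound.* The exponential Chebyshev bound [DZ, Thm. 4.5.3] and exponential tightness give the upper bound with rate $\sup_\phi\{\mu(\phi)-\int\Lambda(\phi)\}$. By bounded approximation $(\mu+dx)$-almost everywhere, this supremum may be taken over bounded Borel $\phi$. If $\mu$ charges a Lebesgue null set, the supremum is infinite. Otherwise, pointwise optimisation gives $\int I(d\mu/dx)$. So the rate is $\mathcal J$. This representation also shows that the sublevel sets of $\mathcal J$ are closed and bounded in mass, hence compact.

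*Lower bound.* By the minimax theorem,
$$\min_{|s-t|\le\epsilon}I_j(s)=\sup_\lambda\{\lambda t-\epsilon|\lambda|-\Lambda_j(\lambda)\}.$$
Suppose $I(t)<\infty$. The concave functions on the right converge locally uniformly to a function bounded above by $I(t)-\epsilon|\lambda|$. Therefore
$$\limsup_j\min_{|s-t|\le\epsilon}I_j(s)\le I(t).\tag9$$

Let $\mathcal O$ be an open set containing a measure $\mu_0$ with $\mathcal J(\mu_0)<\infty$. Partition $[0,1]^m$ into small equal cubes $Q$, and put $t_Q=\mu_0(Q)/|Q|$. For a fine partition and small $\epsilon$, the conditions
$$\big|\nu_R^j(Q)/|Q|-t_Q\big|<2\epsilon\ \text{ for all }Q,\qquad\operatorname{dist}(\mu_R,\nu_R^j)<\epsilon$$
imply $\mu_R\in\mathcal O$.

By independence and Cramér's theorem, the first event has exponential rate at most $\sum_Q|Q|\min_{|s-t_Q|\le\epsilon}I_j(s)$. By (9) and Jensen's inequality, this is at most $\mathcal J(\mu_0)+o(1)$ as $j\to\infty$. By (2), the second condition fails with an exponential rate that tends to infinity with $j$. This proves part 1.

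*The zero of $I$.* By (2), $R^{-m}\mathbb EN_R$ converges to a limit $\gamma$, and the limiting mean masses of the $\nu^j$ tend to $\gamma$. Given $\epsilon>0$, fix a large $j$. Hoeffding's inequality for $\nu^j$, together with (2), gives
$$\mathbb P(|R^{-m}N_R-\gamma|>\epsilon)\le e^{-c_\epsilon R^m}$$
for large $R$. The lower bound of part 1 then forces $I(t)>0$ for $t\ne\gamma$. Since $\min I=-\Lambda(0)=0$, part 2 follows.

### 5.5. Growth of $I$

Proposition 6(a) with $r=\tau^{1/q}/2$ gives $N_R\le C\tau^{m/p}R^m+N_\tau^{\rm bad}$ for $R\ge\tau$. Taking $\tau=C\lambda$ and using part (b), we get $\Lambda(\lambda)\le C\lambda^{1+m/p}$ for $\lambda\ge1$. The Legendre transform gives the lower bounds in part 3.

For the upper bound we may use the periodic field, since both cases have the same $\Lambda$ by §5.3. Choose $\omega\in(2\pi/R)\mathbb Z$ between $7t^{1/m}$ and $8t^{1/m}$. Put $\tau=C\omega^p$ and $h=e^{-\tau}\sum_i\cos(\omega x_i)$. For large $C$, the lower bound on $|a|$ gives $\|h\|^2_{\mathcal H}\le R^m$.

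If $|f-h|<e^{-\tau}$ on $\bar U$, then $f$ has a local maximum in every cell of $U$ bounded by the hyperplanes $\cos(\omega x_i)=-1$. So $N_R\ge tR^m$ for large $R$. By Lemma 7 with $T=4$ and $r=\tau^{1/q}/4$, this has probability at least
$$\exp(-C\tau^{1+m/p}R^m)\ge\exp(-Ct^{1+p/m}R^m).$$
Since $I$ is nondecreasing on $[\gamma,\infty)$, part 1 gives $I(t)\le Ct^{1+p/m}$. ∎

**Remark (decay of $a$ alone is not enough).** Let $m\ge2$ and fix $R\ge2\pi$. Take an even bump function $\psi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\omega_1=5$, $\omega_{j+1}=e^{\omega_j}$, $\epsilon_j=\exp(-\omega_j^{3/2})$, and
$$a(\xi)=\psi(|\xi|)+\sum_j\epsilon_j\psi(|\xi|-\omega_j).$$
The periodic field is entire. Choose $\omega\in(2\pi/R)\mathbb Z$ within $1$ of $\omega_j$.

Require the $O(\omega_{j-1}^m)$ noise coefficients below the $j$th shell to have modulus at most $\epsilon_j^2$. Require the $O(\omega_j^{m-1})$ coefficients in that shell to be within $\omega_j^{-m}$ of those of $\sum_i\cos(\omega x_i)$. These requirements have probability $e^{-o(\omega_j^m)}$. Independently, the higher shells contribute $o(\epsilon_j)$ with probability tending to $1$.

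On this event $f/\epsilon_j=\sum_i\cos(\omega x_i)+o(1)$ uniformly, so $f$ has at least $c\omega_j^m$ local maxima. Thus the critical point count has no finite exponential moment.

## 6. Proof of Theorem 3

Here constants depend only on $m$. Enlarging $C$ in the statement, we may assume that $d$ is large.

The Cameron–Martin norm of $P$ is the Bombieri norm $\|\cdot\|$. For a form $H$ of degree $d$ on $\mathbb C^{m+1}$, it satisfies the standard inequalities
$$|H(X)|\le\|H\||X|^d,\qquad\|\partial_iH\|\le d\|H\|,\qquad\|H\|^2\le\binom{d+m}m\sup_{|X|=1}|H(X)|^2.\tag{10}$$
Outside an event of probability at most $e^{-d^{m+1}}$, we have $\|P\|\le d^{m+1}$. We assume this from now on. Almost surely $P|_{S^m}$ is Morse and has $0$ as a regular value.

The space $\mathbb{RP}^m$ is covered by $m+1$ copies of the chart $\Omega=(-2,2)^m$. Put $\langle w\rangle=(1+|w|^2)^{1/2}$, $\hat x=(1,x)/\langle x\rangle$ and $f(x)=P(\hat x)$. Let $Z$ be the critical set of $f$ in $\Omega$, and let $J=|\det\nabla^2f|$. By Bézout's theorem, $|Z|\le(d+1)^m$.

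**A diagonal family.** Given $y\in Z$, rotate coordinates so that $\hat y=(1,0,\dots,0)$, and write $X=(X_0,X')$. In the new affine chart, the critical points are the real zeros of
$$F(w)=(1+w\cdot w)\nabla_wP(1,w)-d\,P(1,w)\,w.$$
By (10), the entries of $F'$ are polynomials of degree at most $d$, bounded by $d^C\langle w\rangle^d$. The matrix $F'(0)$ is the spherical Hessian of $P$ at $\hat y$.

Let $B_0$ be the Bezoutian of $F$ at $0$. Put $d_1=md+1$ and $b_y(X)=d^{-C}X_0^{d_1}B_0(X'/X_0)$. This form of degree $d_1$ is divisible by $X_0$, so it vanishes at every other critical point in $\mathbb{RP}^m$. Rotating back, we have
$$|b_y(X)|\le|X|^{d_1},\qquad|b_y(\hat y)|\ge d^{-C}J(y).\tag{11}$$

Fix $\tau$ with $C_1\log d\le\tau\le d/16$, where $C_1$ is large. Let $Y=\{y\in Z:J(y)\le e^{-4\tau}\}$.

**Points outside $Y$.** For $|\operatorname{Im}w|\le1/2$, we have $\operatorname{Re}(1+w\cdot w)=\langle w\rangle^2-2|\operatorname{Im}w|^2>0$. So the functions $b_y(1,w)(1+w\cdot w)^{-d_1/2}$ are holomorphic there, and bounded by $e^{Cd|\operatorname{Im}w|^2}$. By Lemma 1 with $T=2$, each ball of radius $\sqrt{\tau/d}$ contains at most $C\tau^m$ points of $Z\setminus Y$. Hence
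$$|Z\setminus Y|\le C(\tau d)^{m/2}.\tag{12}$$

**Points in $Y$.** Let $A=4m^2$, and let $S\subset Y$ with $A^m|S|<|Y|$. Apply Lemma 2 to the family $b_y(1,\cdot)$ with $r=1/d$. By (11), we obtain $z\in Y\setminus S$ and $g$ with
$$|g(w)|\le d^CJ(z)^{-1/(4m)}\big(\langle w\rangle/\langle z\rangle\big)^{d_2},\qquad d_2=\lceil d_1/(4m)\rceil+m+1 .$$
So $g$ is a polynomial of degree at most $d_2$. For large $d$ we have $2d_2+1\le d$.

Put $\tilde g(X)=\langle z\rangle^{d_2}X_0^{d_2}g(X'/X_0)$. For a unit vector $v\in\mathbb R^m$, define the real form of degree $d$
$$H(X)=\tilde g(X)\overline{\tilde g(\bar X)}\,(X\cdot\hat z)^{d-2d_2-1}\,\langle z\rangle\,v\cdot(X'-X_0z).$$
The gradient of $x\mapsto H(\hat x)$ vanishes on $S$ and equals $v$ at $z$. By (10), $\|H\|\le\theta:=d^CJ(z)^{-1/(2m)}$. So $z$ is $\theta$-free over $S$ for the field $\nabla f$, and
$$\theta^mJ(z)=d^{Cm}J(z)^{1/2}\le e^{-\tau}.$$
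Lemma 4 gives $|Y|\le A^m\tau^{-1}\log\Xi$, and Lemma 3 gives $\mathbb E\,\Xi\le C$.

**Conclusion.** We may assume $n\le(d+1)^m$. Take $\tau=cn^{2/m}/d$, with $c$ so small that $\tau\le d/16$ and the right side of (12) is at most $n/2$. The hypothesis on $n$ ensures that $\tau\ge C_1\log d$. By Markov's inequality,
$$\mathbb P(|Z|\ge n)\le Ce^{-\tau n/(2A^m)}+e^{-d^{m+1}}\le\exp(-c'n^{1+2/m}/d).$$
Summing over the charts and adjusting constants proves the bound for critical points.

Let $N$ be the number of antipodal pairs of critical points of $P|_{S^m}$. Morse theory for $P^2/|X|^{2d}$ builds $\mathbb{RP}^m$ from a tubular neighbourhood of $\{P=0\}$ by attaching $N$ cells. Hence $b_*(P)\le N+m+1$, which proves the upper bounds for $b_*$.

For the lower bound, let $\epsilon=(2m3^d)^{-1}$. Require each $\zeta_\alpha$ to lie within $\frac12\epsilon(m+1)^{-d}$ of the value that makes $P(1,x)=\epsilon\Psi_d(x)$. These values lie in $[-1,1]$, and there are at most $Cd^m$ of them. So the event has probability at least $e^{-Cd^{m+1}}$.

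On this event, $|P(1,x)-\epsilon\Psi_d(x)|\le\epsilon/2$ on $[-1,1]^m$. By (∗), the zero set then has at least $(\lceil d/2\rceil-1)^m$ components. This exceeds $\varepsilon d^m$ for large $d$. ∎
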